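\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exe}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\br}{\mathbf R}
\newcommand{\bc}{\mathbf C}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\w}[1]{\langle #1\rangle}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Null solutions and generic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $P$ be a differential operator with $C^\infty$ coefficients in an
open set $X\subset\br^n$, $n\ge2$, and let $S$ be a hypersurface
through $x_0$. A null solution is a solution of $Pu=0$ near $x_0$ which
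vanishes on one side of $S$ but has $x_0$ in its support. Thus
uniqueness for the Cauchy problem means that there are no null
solutions.

For analytic coefficients the dividing line is classical. By Holmgren's
theorem there are no null solutions when $S$ is non-characteristic.
When $S$ is analytic and simply characteristic, they are obtained by
solving a Goursat problem, whatever the analytic lower order terms; see
\cite[Section 5.2]{H63} and Mizohata \cite{Mi}. Komatsu \cite{Ko}
treated characteristics of constant multiplicity. For constant
coefficients, every characteristic half space carries a null solution
\cite[Theorem 8.6.7]{H}.

For smooth coefficients the first half of this picture has been much
studied. The uniqueness theorems of Calder\'on \cite{Ca} and
H\"ormander \cite[Chapter 28]{H} impose conditions at \emph{all} zeros
of the principal symbol of the form $\xi+\tau\nu$, where $\xi$ is real,
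$\tau\in\bc$ and $\nu$ is the conormal of $S$. When the conditions
fail, one can often find a smooth potential $V$ such that $P+V$ has a
null solution; see Cohen \cite{Co}, Pli\'s \cite{Pl}, H\"ormander
\cite{H75} and Alinhac \cite{Al}. By Alinhac and Baouendi \cite{AB}
this happens for the wave operator and a timelike hyperplane.
Analyticity in some of the variables restores uniqueness in such cases
\cite{Ta,RZ}.

We are concerned with the second half. Does a simply characteristic
hypersurface carry null solutions when the coefficients are only
smooth? The constructions just mentioned do not answer this, since they
change the operator. With a complex principal symbol there may be no
non-constant solutions at all \cite{Ni,JT}, so the natural class
consists of operators of real principal type. These have many local
solutions, and as far as we know the question has remained undecided
for them.

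We shall show that the answer is no, except for operators of order one
and for operators of order two in at most three variables
(Theorem~\ref{classthm}). For example, the equation
\begin{equation}\label{model}
 \partial_{x_1}\Delta u+Vu=0\qquad\text{in }\br^2
\end{equation}
has null solutions along the lines $x_2=\text{constant}$ for every
analytic $V$. But for generic $V\in C^\infty$, a solution in a
connected open set vanishes identically if it vanishes near one point.

This follows from a uniqueness theorem for arbitrary square systems
with smooth coefficients, Theorem~\ref{mainthm}. It says that for
generic potentials \emph{one} simple non-real root $\tau$ is enough for
uniqueness. Nothing is assumed about the other roots, and $S$ may be
characteristic. In particular, for every smooth Lorentz metric the
conclusion of Holmgren's theorem holds for the wave equation with a
generic potential, and the equations of elasticity with a generic
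potential have no solution whose support is bounded by a shear front.
When $P$ is analytic and $S$ is non-characteristic, generic uniqueness
is a soft consequence of Holmgren's theorem and the density of the
polynomials. That argument is not available for a fixed smooth $P$, and
in \eqref{model} the polynomial potentials are all exceptional.

\section{Statement of results}

Let $P=\sum_{|\alpha|\le m}P_\alpha(x)D^\alpha$, where $m\ge1$,
$D=-i\partial$, and the $P_\alpha$ are smooth complex $N\times N$
matrices. We denote by $p(x,\xi)$ the determinant of the principal
symbol. All pairings $\w{\cdot,\cdot}$ are bilinear, and $P^t$ is the
transpose of $P$. The potentials belong to the Fr\'echet space
\[
 \mathcal P=C^\infty(X,\bc^{N\times N}).
\]
A subset of $\mathcal P$ is residual if it contains a countable
intersection of dense open sets. It is then dense by Baire's theorem.

\begin{defn}
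Let $\varphi\in C^2$ be real near $x_0\in X$, with $\varphi(x_0)=0$ and
$\varphi'(x_0)\ne0$. A \emph{null solution} of $P$ at $(x_0,\varphi)$
is a distribution $u$ in a neighborhood of $x_0$ such that
\[
 Pu=0,\qquad x_0\in\supp u\subset\{\varphi\ge0\}.
\]
If there is one, we call $\varphi'(x_0)$ a \emph{front normal} of $P$
at $x_0$.
\end{defn}

An operator without front normals has the unique continuation property.
Indeed, if the support of a solution in a connected open set is neither
empty nor the whole set, then it can be touched from the outside by a
ball.

We shall use two conditions. The first concerns a point $x_0$ and a
covector $\nu\in\br^n\setminus0$:
\begin{equation}\label{root}
 \tau\mapsto p(x_0,\xi+\tau\nu)\ \text{ has a simple non-real zero for
 some }\xi\in\br^n.
\end{equation}
The second concerns a pair $(x_0,\varphi)$. It requires that there be
$\zeta\in\bc^n$ such that
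\begin{equation}\label{brack}
 \im\zeta=\varphi'(x_0),\qquad p=0,\qquad
 \im\w{p'_x,\ol{p'_\xi}}+\w{\varphi''p'_\xi,\ol{p'_\xi}}<0
 \quad\text{at }(x_0,\zeta).
\end{equation}
This is H\"ormander's pseudo-convexity inequality for the weight
$-\varphi$, assumed at a single zero.

\begin{thm}\label{mainthm}
There is a residual set $\mathcal V\subset\mathcal P$ with the
following property. If $V\in\mathcal V$, then $P+V$ has no null
solution at any $(x_0,\varphi)$ for which either
\begin{itemize}
\item[(i)] condition \eqref{root} holds with $\nu=\varphi'(x_0)$, or
\item[(ii)] $N=1$, the coefficients of $P$ are real analytic near
$x_0$, and \eqref{brack} holds.
\end{itemize}
\end{thm}

The same set $\mathcal V$ serves for all points and all hypersurfaces.
We say that a scalar operator is of \emph{real principal type} if $p$
is real and $p'_\xi(x,\xi)\ne0$ for real $\xi\ne0$. The lower order
terms may be complex. For this class we can answer the question of the
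introduction in every order and dimension.

\begin{thm}\label{classthm}
Let $m\ge1$ and $n\ge2$.
\begin{itemize}
\item[(a)] If $m=1$, or if $m=2$ and $n\le3$, then every operator of
real principal type of order $m$ with smooth coefficients has
$C^\infty$ null solutions at each point, and on each side, of every
smooth characteristic hypersurface.
\item[(b)] For all other $m$ and $n$ there is such an operator in
$\br^n$, and a characteristic hyperplane through $0$, such that there
is no null solution at $0$ on either side. If $m\ge3$, the operator can
be chosen with constant principal part and with the unique continuation
property.
\end{itemize}
\end{thm}

\begin{rem}
Our potentials are complex and depend on all the variables. We prove
nothing about real or time independent potentials, and the proof does
not exhibit a particular element of $\mathcal V$. Conditions (i) and
(ii) are not claimed to be necessary in general, but
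Example~\ref{hypex} shows that (i) is sharp for strictly hyperbolic
operators.
\end{rem}

Uniqueness is dual to density of the range of the transpose. To obtain
that density we shall solve the transposed equation, after a small
change of the potential, with a solution that is very small beyond a
given level surface.

\begin{defn}\label{admdef}
Let $t$ be a smooth real function near $x_0$ with $t(x_0)=0$. We call
$t$ \emph{admissible} at $x_0$ if there are an open neighborhood $Y$ of
$x_0$ and a dense set $\mathcal P_0\subset\mathcal P$ with the
following property. For all $V_0\in\mathcal P_0$, $k\in\mathbf N$,
$\delta>0$ and $\chi\in C_0^\infty(Y\cap\{t<\delta\},\bc^N)$ there are,
for large $\lambda$, vectors $v_\lambda\in C^\infty(Y)$ and matrices
$W_\lambda\in C^k(Y)$ such that
\begin{equation}\label{adm}
 (P+V_0+W_\lambda)^tv_\lambda=\chi\quad\text{in }Y,
\end{equation}
and $W_\lambda\to0$ in $C^k(Y)$, $v_\lambda\to0$ in
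$C^\infty(Y\cap\{t>\delta\})$ as $\lambda\to\infty$. Convergence means
uniform convergence of the derivatives on compact sets.
\end{defn}

\begin{prop}\label{admprop}
If \eqref{root} holds with $\nu=t'(x_0)\ne0$, then $t$ is admissible at
$x_0$.
\end{prop}

This is the main step. The eikonal equation is complex and can only be
solved to infinite order on a hypersurface. In Sections~\ref{eik}
and~\ref{transp} we therefore construct a solution in a thin layer
around each level surface of $t$, and in Section~\ref{glue} we join the
layers. The method of adding overlapping exponential solutions,
flattening the error where they cancel, and dividing to obtain a
potential comes from the counterexamples in \cite{Co,Pl,H75,Al}. Here
it is applied to the transposed equation, and so it yields uniqueness.
The category argument, which is in the spirit of \cite{JT}, is given in
Section~\ref{pfmain}. Theorem~\ref{classthm} is proved in
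Section~\ref{pfclass}.

\section{Examples}

In this section $V$ belongs to the set $\mathcal V$ of
Theorem~\ref{mainthm}.

\begin{exe}\label{ucpex}
Let $n\ge2$, $l\ge0$, and let $P=p(D)$, where
\[
 p(\xi)=|\xi|^2\,(|\xi|^2+\xi_1^2)^l\,g(\xi),\qquad
 g(\xi)=\xi_1\quad\text{or}\quad g(\xi)=2\xi_1^2-|\xi|^2 .
\]
This gives a non-elliptic operator of real principal type of any order
$m\ge3$. Given $\nu\ne0$, choose a real $\xi$ not parallel to $\nu$,
with $\xi_1\ne0$, and put $\zeta=\xi+\tau\nu$. Then $\w{\zeta,\zeta}$
has two simple non-real zeros $\tau$. At these $\zeta_1\ne0$, so the
other factors of $p$ do not vanish. Thus \eqref{root} holds for every
$\nu$, and $P+V$ has no front normals.
\end{exe}

\begin{exe}\label{ultraex}
Let $n\ge4$, and let $P=p(x,D)$ with
\[
 p=\xi_1\xi_2+\xi_3\xi_4+x_2(\xi_3^2-\xi_4^2)+\sum_{j\ge5}\xi_j^2 .
\]
This real quadratic form is non-degenerate for all $x$, and the
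hyperplane $x_1=0$ is characteristic. Let $x_0=0$. For $\varphi=x_1$
take $\zeta=(i,0,1,0,\dots,0)$, and for $\varphi=-x_1$ take
$\zeta=(-i,0,0,1,0,\dots,0)$. In both cases $p=0$ and
$\w{p'_x,\ol{p'_\xi}}=-i$, so \eqref{brack} holds. Hence $P+V$ has no
null solution at $0$ on either side of the hyperplane.
\end{exe}

\begin{exe}\label{hypex}
Let $n\ge3$, and let $P$ be a scalar operator of order $m\ge2$ with
real principal symbol, strictly hyperbolic with respect to $\nu_0$. Let
$\Gamma=\Gamma_x$ be the component of $\nu_0$ in
$\{\xi:p(x,\xi)\ne0\}$, which is a convex cone. We claim that all front
normals of $P+V$ lie in $\pm\partial\Gamma$. Thus only the fastest
characteristic sheet can bound the support of a solution. Conversely,
that sheet does so for every potential, by Proposition~\ref{hypprop}.

Normals in $\pm\Gamma$ are excluded by uniqueness for the strictly
hyperbolic Cauchy problem \cite[Section 23.2]{H}. It remains to verify
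\eqref{root} for $\nu\notin\pm\ol\Gamma$. Since the real zeros of $p$
are simple, $\partial\Gamma\setminus0$ is open and closed in the set of
non-zero real zeros. Also, $\ol\Gamma$ contains no line. Indeed, if
$\pm\xi\in\ol\Gamma$, then $\tau=0$ is the only zero of
$p(x,\xi+\tau\nu_0)$, and as $m\ge2$ this forces $\xi=0$.

Let $\pi$ be the projection onto $\br^n/\br\nu$. Then $\pi\ol\Gamma$ is
a closed convex cone without lines in a space of dimension at least
two. It therefore has a boundary point $\pi\xi\ne0$, with
$\xi\in\partial\Gamma$. The polynomial $p(x,\xi+\tau\nu)$ vanishes at
$\tau=0$. It does not vanish identically, for otherwise the plane
spanned by $\xi$ and $\nu$ would lie in $\partial\Gamma$. If we move
$\xi$ slightly so that $\pi\xi\notin\pi\ol\Gamma$, the zeros near $0$
cannot be real. So there are non-real zeros for an open set of $\xi$.
They are simple for generic $\xi$, since $p(x,\cdot)$ has no repeated
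factor. This proves the claim.

For $m=2$ we find that the wave equation of any smooth Lorentz metric,
with any smooth first order terms and a generic potential, has unique
continuation across every non-characteristic $C^2$ hypersurface. The
counterexamples in \cite{AB} show that some potentials must be
excluded.
\end{exe}

\begin{exe}
Let $P$ be the system of isotropic elastodynamics with smooth
coefficients, in $d\ge2$ space variables. Write $\xi=(\xi_0,\xi')$,
with $\xi_0$ dual to time. Up to a non-vanishing factor,
\[
 p=(\xi_0^2-c_S^2|\xi'|^2)^{d-1}(\xi_0^2-c_P^2|\xi'|^2),
 \qquad 0<c_S<c_P .
\]
Suppose that the last factor is negative at $\nu$. It is then negative
definite on the plane spanned by $\nu$ and some real $\xi$ with
$\xi_0\ne0$, so it has simple non-real zeros on the line $\xi+\tau\nu$.
The time component of $\xi+\tau\nu$ is non-zero there, so the first
factor does not vanish. Thus \eqref{root} holds, and no front of a
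solution of $(P+V)u=0$ moves more slowly than the pressure waves. For
constant coefficients and $V=0$, by contrast, there are plane shear
waves supported in a half space.
\end{exe}

\begin{exe}
Let $P$ be elliptic, and assume that for each $x$ the polynomial
$p(x,\cdot)$ has an irreducible factor of multiplicity one. For any
$\nu\ne0$ and generic real $\xi$, that factor gives simple zeros of
$p(x,\xi+\tau\nu)$. They are non-real by ellipticity. Hence $P+V$ has
the unique continuation property, however the complex characteristics
cross.
\end{exe}

\section{The eikonal equation}\label{eik}

In Sections~\ref{eik}--\ref{glue} we prove Proposition~\ref{admprop},
with $\mathcal P_0=\mathcal P$. We take $t$ as the first of local
coordinates $x=(t,y)$ centered at $x_0$, with dual variables
$(\tau,\eta)$. We write $Q=(P+V_0)^t$ in these coordinates and denote
its principal symbol by $q$. This symbol does not depend on $V_0$, and
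$\det q=\pm p$.

After multiplying the zero in \eqref{root} by a real number, we obtain
$\zeta_0=(\tau_0,\eta_0)$ with $\eta_0$ real and
\begin{equation}\label{zeta0}
 p(0,\zeta_0)=0,\qquad \partial_\tau p(0,\zeta_0)\ne0,\qquad
 \im\tau_0=1 .
\end{equation}
The phase will depend on a real parameter $s$, which gives the position
of the layer.

\begin{prop}\label{eikprop}
There are a smooth strictly increasing function $f$ on $\br$, constants
$\kappa_0>0$ and $\sigma\in\br$, and a smooth function $\Phi(s,x)$ with
$\Phi'_x(0,0)=\zeta_0$, such that near $(s,x)=(0,0)$:
\begin{itemize}
\item[(a)] $p(x,\Phi'_x)$ vanishes to infinite order when $t=s$;
\item[(b)] $\im\Phi=f(t)+\kappa(s,x)(t-s)^2$, where
$\kappa_0\le\kappa\le2\kappa_0$;
\item[(c)] the real covector
$\gamma=\re\partial_s\Phi'_x-\sigma\im\partial_s\Phi'_x$ satisfies
$p(x,\gamma)\ne0$.
\end{itemize}
\end{prop}

\begin{proof}
By \eqref{zeta0} there is a smooth root $\tau(x,\eta)$ of $p$, for real
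$(x,\eta)$ near $(0,\eta_0)$, with $\tau(0,\eta_0)=\tau_0$. Euler's
identity gives $\w{\eta_0,\partial_\eta\im\tau}=1$ at $(0,\eta_0)$, so
$\partial_\eta\im\tau\ne0$ there. Hence the real Hamilton--Jacobi
equation
\begin{equation}\label{hj}
 \im\tau(t,y,\psi'_y(t,y))=1,\qquad \psi'_y(0,0)=\eta_0,
\end{equation}
in which $t$ is a parameter, has a smooth real solution near $0$.

Next we choose $\Psi(s,x)$ with
\[
 \Psi=\psi(s,y),\qquad
 \partial_t\Psi=\tau(s,y,\psi'_y(s,y))\qquad\text{when }t=s,
\]
such that $p(x,\Psi'_x)$ vanishes to infinite order when $t=s$. Since
$\partial_\tau p\ne0$, this requirement determines the higher $t$
derivatives of $\Psi$ at $t=s$ successively, as smooth functions of
$(s,y)$. Borel's theorem then gives $\Psi$. By \eqref{hj},
\[
 \im\Psi=(t-s)+(t-s)^2R(s,x)
\]
with $R$ smooth. For a constant $K>0$ we put
\[
 f(t)=(1-e^{-Kt})/K,\qquad \Phi(s,x)=if(s)+f'(s)\Psi(s,x).
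\]
Then $\Phi'_x(0,0)=\zeta_0$, and (a) holds by homogeneity. Taylor's
formula for $f$ gives the identity in (b), with $\kappa$ smooth and
$\kappa(0,0)=K/2+R(0,0)$.

The polynomial $\tau\mapsto p(0,\tau,\eta_0)$ is not identically zero.
So we can choose $\sigma\in\br$ such that $p(0,\gamma_0)\ne0$, where
$\gamma_0=(\re\tau_0-\sigma,\eta_0)$. At the origin we have
$\partial_s\Phi'_x=-K\zeta_0+\partial_s\Psi'_x$, and therefore
$\gamma(0,0)=-K\gamma_0+O(1)$ as $K\to\infty$. We fix $K$ so large that
$\kappa(0,0)>0$ and $p(0,\gamma(0,0))\ne0$. Then (b) and (c) hold in a
small neighborhood, with $\kappa_0=2\kappa(0,0)/3$.
\end{proof}

\section{The transport equations}\label{transp}

Let $\lambda$ be large and put
\[
 \varepsilon=\lambda^{-1/4}.
\]
We call a function of $x$ and $\lambda$ \emph{tempered} on a set, which
may depend on $\lambda$, if each $x$ derivative is $O(\lambda^C)$ there
for some $C$. We call it \emph{negligible} if each $x$ derivative is
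$O(\lambda^{-C})$ for every $C$. All such bounds will be uniform in
$s$, and later in the index of the layer. The product of a tempered and
a negligible function is negligible. Components of vectors are denoted
by superscripts.

\begin{prop}\label{trprop}
After renumbering the components, there is $a>0$, independent of $V_0$,
such that Proposition~\ref{eikprop} holds near $[-2a,2a]\times\ol Y$,
where $Y=\{|t|<a,\ |y|<a\}$, and such that the following is true. For
every $V_0$ there is a vector $A(s,x,\lambda)$, bounded in $C^\infty$
as $\lambda\to\infty$, for which
\begin{equation}\label{layer}
 |A^1-1|\le1/2\quad\text{and}\quad
 r=e^{-i\lambda\Phi}Q(e^{i\lambda\Phi}A)\ \text{ is negligible}
\end{equation}
when $x\in Y$, $|t-s|\le\varepsilon$ and $\lambda$ is large.
\end{prop}

\begin{proof}
Let $M=mN$. Let $\wt Q$ be a differential operator of order $M-m$ whose
principal symbol is the adjugate matrix $\wt q$ of $q$. Then $Q\wt Q$
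has the scalar principal symbol $\det q$, and
\[
 e^{-i\lambda\Phi}Q\wt Q\,e^{i\lambda\Phi}
 =\lambda^M\det q(x,\Phi'_x)+\sum_{l=1}^M\lambda^{M-l}T_l .
\]
Here the $T_l$ are differential operators in $x$ depending smoothly on
$s$. The operator $T_1$ is the sum of the scalar vector field
$\w{(\det q)'_\xi(x,\Phi'_x),D}$ and a matrix. By \eqref{zeta0}, its
coefficient of $D_t$ is non-zero in a neighborhood of the origin which
does not depend on $V_0$.

Since $\partial_\tau\det q=\operatorname{Tr}(\wt q\,\partial_\tau q)$,
we have $\wt q(0,\zeta_0)\ne0$. After renumbering, we can choose
$e\in\bc^N$ with $(\wt q(0,\zeta_0)e)^1=1$. We take $a$ so small that
the preceding statements hold near $[-2a,2a]\times\ol Y$, and that
$|(\wt q(x,\Phi'_x)e)^1-1|\le1/4$ there.

The transport equations are
\[
 \sum_{l=1}^M T_la_{j+1-l}=0,\qquad j\ge0,
\]
where $a_j=0$ for $j<0$. We solve them successively to infinite order
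at $t=s$, by Taylor expansion and Borel's theorem, with data $a_0=e$
and $a_j=0$ for $j>0$. Let $\wt A\sim\sum\lambda^{-j}a_j$ be an
asymptotic sum in $C^\infty$, and put
\[
 A=\lambda^{m-M}e^{-i\lambda\Phi}\wt Q(e^{i\lambda\Phi}\wt A)
  =\wt q(x,\Phi'_x)a_0+O(\lambda^{-1}).
\]
When $|t-s|\le\varepsilon$ we have $a_0=e+O(\varepsilon)$, which gives
the first part of \eqref{layer}. The error $r$ has an asymptotic
expansion in powers of $\lambda$ whose coefficients vanish to infinite
order at $t=s$. It is therefore negligible when
$|t-s|\le\lambda^{-1/4}$.
\end{proof}

\section{The gluing of the layers}\label{glue}

Let $V_0$, $k$, $\delta$ and $\chi$ be as in Definition~\ref{admdef}.
For integers $j$ with $|j\varepsilon|\le2a$ we put $s_j=j\varepsilon$
and
\[
 E_j=\exp\big(\lambda f(\delta)+i\lambda\Phi(s_j,\cdot)\big).
\]
We write $A_j$ and $r_j$ for $A$ and $r$ at $s=s_j$. By
Proposition~\ref{eikprop}(b),
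\begin{equation}\label{size}
 |E_j|=\exp\big(\lambda(f(\delta)-f(t))
 -\lambda\kappa(s_j,x)(t-s_j)^2\big).
\end{equation}
Since $\lambda\varepsilon^2=\lambda^{1/2}$, and $f(\delta)-f(t)$ has a
positive lower bound on $\supp\chi$, the function $\chi/E_j$ is
negligible when $|t-s_j|\le\varepsilon$.

Consider the slab
\[
 Y_j=\{x\in Y:\ 0\le\ell\le1\},\qquad \ell=(t-s_j)/\varepsilon .
\]
If $\ell\le2/5$, then
$\kappa_0(1-\ell)^2-2\kappa_0\ell^2\ge\kappa_0/25$. By \eqref{size} and
symmetry we obtain that
\begin{equation}\label{dom}
 \begin{aligned}
 &E_{j+1}/E_j\ \text{ is negligible when }0\le\ell\le2/5,\\
 &E_j/E_{j+1}\ \text{ is negligible when }3/5\le\ell\le1 .
 \end{aligned}
\end{equation}
In the middle of the slab the two waves may cancel. We shall enclose
the zeros in a family of non-characteristic hypersurfaces. The level
surfaces of $t$ cannot be used for this, since they may be
characteristic. In $Y_j$ we put
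\[
 F=i\lambda\big(\Phi(s_{j+1},\cdot)-\Phi(s_j,\cdot)\big)
   +\log A_{j+1}^1-\log A_j^1,
\]
so that $e^F=E_{j+1}A^1_{j+1}/(E_jA^1_j)$, and
\[
 h=\im F+\sigma\re F,\qquad z=1+e^{ih},\qquad
 \mu=\max(|E_j|,|E_{j+1}|).
\]
The function $h$ is real and tempered, so $z$ is tempered and
$|z|\le2$.

\begin{lem}\label{zlem}
For large $\lambda$ the matrix $q(x,Dz)$ has a tempered inverse in
$Y_j$. Moreover, there is $c>0$ such that
\begin{equation}\label{lower}
 |E_jA_j^1+E_{j+1}A_{j+1}^1|\ge c\mu|z|\qquad\text{in }Y_j .
\end{equation}
\end{lem}

\begin{proof}
By Taylor's formula in $s$,
\[
 h'_x=\lambda\varepsilon\big(\gamma(s_j,x)+O(\varepsilon)\big)+O(1).
\]
Since $q(x,Dz)=e^{imh}q(x,h'_x)$, the first statement follows from
Proposition~\ref{eikprop}(c).

As $1/2\le|A^1|\le3/2$, the second statement will follow from
\[
 |1+e^F|\ge c'\max(1,|e^F|)\,|z| .
\]
This is clear when $|\re F|\ge1$. Otherwise we write $F=i\pi(2l+1)+F_0$
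with $l\in\mathbf Z$ and $|\im F_0|\le\pi$. Then
$|1+e^F|=|1-e^{F_0}|\ge c''|F_0|$, while
\[
 |z|=|1-e^{i(\im F_0+\sigma\re F_0)}|\le(1+|\sigma|)|F_0| .\qedhere
\]
\end{proof}

\begin{lem}\label{flatlem}
Let $E$ be $E_j$ or $E_{j+1}$, let $g$ be negligible in $Y_j$, and let
$L\in\mathbf N$. Then there are negligible vectors $b$ and $\wt g$ in
$Y_j$ such that
\[
 Eg+Q(Ezb)=Ez^L\wt g .
\]
\end{lem}

\begin{proof}
The operator $Q_E=E^{-1}QE$ has tempered coefficients and principal
symbol $q$. By Leibniz' rule, for $l\ge0$,
\[
 Q_E(z^{l+m}b)=\frac{(l+m)!}{l!}\,z^l\,q(x,Dz)b+z^{l+1}B_lb,
\]
where $B_l$ is a differential operator with tempered coefficients.
Starting from $g_0=g$, we define
\[
 b_l=-\frac{l!}{(l+m)!}\,q(x,Dz)^{-1}g_l,\qquad g_{l+1}=B_lb_l .
\]
These vectors are negligible by Lemma~\ref{zlem}, and
$z^lg_l+Q_E(z^{l+m}b_l)=z^{l+1}g_{l+1}$. We take
$b=\sum_{l<L}z^{l+m-1}b_l$ and $\wt g=g_L$.
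\end{proof}

\begin{proof}[Proof of Proposition~\ref{admprop}]
We apply Lemma~\ref{flatlem} twice in each slab $Y_j$, with $L=k+2$.
First we take $E=E_j$ and $g=r_j-\chi/E_j$, and denote the resulting
$b$, $\wt g$ by $b_j^+$, $g_j^+$. Then we take $E=E_{j+1}$ and
$g=r_{j+1}$, and denote them by $b_j^-$, $g_j^-$. Choose
$\theta\in C_0^\infty(-1,1)$ equal to $1$ on $[-3/4,3/4]$, and
$\wt\theta\in C_0^\infty(1/4,3/4)$ equal to $1$ on $[1/3,2/3]$. We
define $v=v_\lambda\in C^\infty(Y)$ by
\[
 v=\sum_j\theta\Big(\frac{t-s_j}{\varepsilon}\Big)E_jA_j
  +\sum_j\wt\theta\Big(\frac{t-s_j}{\varepsilon}\Big)
   \,z\,(E_jb_j^++E_{j+1}b_j^-),
\]
where $z$ in the $j$th term is the function belonging to $Y_j$. At most
three terms are non-zero at any point, so \eqref{size} shows that
$v\to0$ in $C^\infty(Y\cap\{t>\delta\})$. We put
\[
 w=(\chi-Qv)/v^1\quad\text{where }v^1\ne0,\qquad
 w=0\quad\text{where }v^1=0,
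\]
and examine $w$ in the slab $Y_j$.

When $0\le\ell\le2/5$, it follows from \eqref{layer} and \eqref{dom}
that $v/E_j-A_j$ and $(\chi-Qv)/E_j$ are negligible. Thus $v^1\ne0$
there, and $w$ is smooth and negligible. The same holds when
$3/5\le\ell\le1$, with $j+1$ in place of $j$.

When $1/3\le\ell\le2/3$, the three cut-off functions which occur are
equal to $1$. Hence
\begin{equation}\label{mid}
 Qv-\chi=z^{k+2}(E_jg_j^++E_{j+1}g_j^-).
\end{equation}
Since the $b_j^\pm$ are negligible, \eqref{lower} gives
$|v^1|\ge c\mu|z|/2$ for large $\lambda$. In particular, $v^1$ can only
vanish where $z=0$, and there $Qv=\chi$ and $w=0$.

Let $|\alpha|\le k$. Where $z\ne0$, the derivative $\partial^\alpha w$
is a linear combination of terms
\[
 \partial^\beta(\chi-Qv)\,\partial^{\beta_1}v^1\cdots
 \partial^{\beta_l}v^1\,(v^1)^{-l-1},\qquad |\beta|+l\le|\alpha| .
\]
By \eqref{mid}, the first factor is
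$O(\lambda^{-C}\mu|z|^{k+2-|\beta|})$ for every $C$. Each derivative of
$v^1$ is bounded by $\mu$ times a power of $\lambda$. The powers of
$\mu$ cancel, and we obtain
\[
 |\partial^\alpha w|=O(\lambda^{-C}|z|^{k+1-|\alpha|})
 \qquad\text{for every }C .
\]
These derivatives tend to $0$ at the set $\{z=0\}$, which is a smooth
hypersurface because $h'_x\ne0$. So $w$ is of class $C^k$ across that
set.

We have shown that $w\in C^k(Y)$, that $w\to0$ in $C^k(Y)$, and that
$Qv+v^1w=\chi$ in all of $Y$. Let $W_\lambda$ be the matrix whose
transpose has first column $w$ and all other columns zero. Then
\eqref{adm} holds.
\end{proof}

\section{The proof of Theorem \ref{mainthm}}\label{pfmain}

We first find an admissible function in case (ii). No gluing is needed
here, since the eikonal equation can be solved exactly. The choice of
phase is H\"ormander's \cite[Section 6.1]{H63}; we include the proof.

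\begin{lem}\label{anlem}
In case \textup{(ii)} of Theorem~\ref{mainthm} there are $c>0$ and a
function $t$, admissible at $x_0$, such that $t\ge\varphi+c|x-x_0|^2$
near $x_0$.
\end{lem}

\begin{proof}
Assume $x_0=0$. Put $a=p'_\xi(0,\zeta)$ and
$g=-p'_x(0,\zeta)-i\varphi''(0)a$. Then \eqref{brack} says that
$\im\w{g,\bar a}>0$, so $a\ne0$. We claim that $g=Ba$ for some
symmetric matrix $B$ with $\im B$ positive definite.

The vectors $Ba$ of this kind form an open convex cone. If $g$ is not
in it, there is $b\ne0$ such that $\im\w{g,b}\le0$, while
$\im\w{Ba,b}\ge0$ for all symmetric $B$ with $\im B\ge0$. Taking
$B=\beta\,x\otimes x$, with $x$ real and $\im\beta\ge0$, we find that
$\w{a,x}\w{b,x}\ge0$ on $\br^n$. Two non-zero linear forms have a
non-negative product only if one is a positive multiple of the
conjugate of the other. This contradicts $\im\w{g,\bar a}>0$ and proves
the claim.

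The matrix $H=i\varphi''(0)+B$ satisfies $p'_x+Hp'_\xi=0$ at
$(0,\zeta)$. We may assume that $a_n\ne0$. By the Cauchy--Kovalevsky
theorem there is a holomorphic solution of $p(x,\Psi')=0$ near $0$,
with $\Psi'(0)=\zeta$ and
\[
 \Psi=\w{\zeta,x}+\w{Hx,x}/2\qquad\text{when }x_n=0 .
\]
The symmetric form $\Psi''(0)-H$ vanishes on the hyperplane $x_n=0$ and
has the transversal vector $a$ in its kernel, so it is zero. Hence
$t=\im\Psi$ satisfies the stated inequality.

Let $\mathcal P_0$ be the set of polynomials, which is dense in
$\mathcal P$. Choose holomorphic coordinates, ranging over a polydisc,
in which the vector field $\w{p'_\xi(x,\Psi'),\partial}$ is a
coordinate derivative. Let $Y$ be a real neighborhood of $0$ which is
relatively compact in this coordinate patch. For $V_0\in\mathcal P_0$,
the transport equations for $Q=(P+V_0)^t$ are linear ordinary
differential equations with holomorphic coefficients in the polydisc.
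They have holomorphic solutions $a_0,\dots,a_{m-1}$ there, and we can
take $a_0$ without zeros. Put
\[
 v_\lambda=e^{\lambda\delta+i\lambda\Psi}\sum_{j<m}\lambda^{-j}a_j,
 \qquad W_\lambda=(\chi-Qv_\lambda)/v_\lambda .
\]
For large $\lambda$ we have $v_\lambda\ne0$ in $Y$, and
$Qv_\lambda/v_\lambda=O(\lambda^{-1})$ in $C^\infty(Y)$. The
exponential factor has modulus $e^{\lambda(\delta-t)}$. Therefore
$\chi/v_\lambda\to0$ in $C^\infty(Y)$, and $v_\lambda\to0$ in
$C^\infty(Y\cap\{t>\delta\})$. Thus $t$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
By a rational ball we mean an open ball with rational center and
radius. Consider triples $(B,G,\omega)$, where $\omega\subset B\Subset
X$ are rational balls and $G$ is a finite union of rational balls. Let
$\mathcal V(B,G,\omega)$ be the set of all $V\in\mathcal P$ for which
\[
 u\in\mathcal D'(B),\quad(P+V)u=0,\quad\supp u\subset G
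 \quad\Longrightarrow\quad u=0\ \text{ in }\omega .
\]
We define $\mathcal V$ as the intersection of those sets
$\mathcal V(B,G,\omega)$ which are residual. There are only countably
many triples, so $\mathcal V$ is residual.

Suppose that $V_1\in\mathcal V$ and that $P+V_1$ has a null solution
$u_1$ at a pair $(x_0,\varphi)$ satisfying (i) or (ii). Then there is
an admissible function $t$ at $x_0$ such that
\begin{equation}\label{touch}
 t>0\quad\text{on }\supp u_1\setminus\{x_0\}\ \text{ near }x_0 .
\end{equation}
In case (i) we take $t=\w{\varphi'(x_0),x-x_0}+C|x-x_0|^2$ with $C$
large, and use Proposition~\ref{admprop}. In case (ii) we use
Lemma~\ref{anlem}. Let $Y$ and $\mathcal P_0$ be given by
Definition~\ref{admdef}.

Choose a rational ball $B\ni x_0$ with $\ol B\subset Y$, so small that
$u_1$ is defined and \eqref{touch} holds near $\ol B$. Let
$\varrho\in C_0^\infty(B)$ be equal to $1$ near $x_0$. By \eqref{touch}
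there is $\delta>0$ such that the compact set
$\supp d\varrho\cap\{t\le\delta\}$ does not meet $\supp u_1$. We can
therefore cover $\supp u_1\cap\ol B$ by a finite union $G$ of rational
balls such that
\begin{equation}\label{Gdef}
 \ol G\cap\supp d\varrho\subset\{t>\delta\}.
\end{equation}
Finally, let $\omega\ni x_0$ be a rational ball in which $\varrho=1$
and $t<\delta$. We shall prove that $\mathcal V(B,G,\omega)$ is
residual. It then contains $V_1$, so $u_1=0$ in $\omega$, which is a
contradiction.

For $\chi\in C_0^\infty(\omega,\bc^N)$ and $j\ge1$, let
$\mathcal O(\chi,j)$ be the set of all $V\in\mathcal P$ for which there
is a smooth $g$ with $\supp g\subset\supp\varrho$ and
\begin{equation}\label{approx}
 \sum_{|\alpha|\le j}\sup_G
 \big|\partial^\alpha\big((P+V)^tg-\chi\big)\big|<1/j .
\end{equation}
This set is open, since the same $g$ can be used for nearby potentials.

To see that it is dense, take $V_0\in\mathcal P_0$ and any $k\ge j$,
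and let $v_\lambda$ and $W_\lambda$ be as in Definition~\ref{admdef}.
Choose $\wt\varrho\in C_0^\infty(Y)$ equal to $1$ on $\ol B$, and put
$g=\varrho v_\lambda$. Then
\[
 (P+V_0+\wt\varrho W_\lambda)^tg-\chi=[P^t,\varrho]v_\lambda .
\]
By \eqref{Gdef}, the right hand side tends to $0$ uniformly on $G$,
with all derivatives. Thus for large $\lambda$ the $C^k$ potential
$V_0+\wt\varrho W_\lambda$ satisfies \eqref{approx}, and it is as close
to $V_0$ in $C^k$ as we wish. We now fix $\lambda$ and $g$, and
regularize $\wt\varrho W_\lambda$. Since $k\ge j$, both properties are
preserved. As $k$ is arbitrary, $V_0$ is in the closure of
$\mathcal O(\chi,j)$, so this set is dense.

Let $\chi$ run through a countable set of test functions which
separates the distributions in $\omega$, and let $V$ belong to all the
corresponding sets $\mathcal O(\chi,j)$. Suppose that
$u\in\mathcal D'(B)$, $(P+V)u=0$ and $\supp u\subset G$. If $g_j$
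satisfies \eqref{approx}, then
\[
 \w{u,\chi}=\w{u,\chi-(P+V)^tg_j}.
\]
The test functions on the right are supported in $\supp\varrho$. They
tend to $0$ with all derivatives in the neighborhood $G$ of the compact
set $\supp u\cap\supp\varrho$. Hence $\w{u,\chi}=0$, and $u=0$ in
$\omega$. So $\mathcal V(B,G,\omega)$ is residual, and the proof is
complete.
\end{proof}

\section{The proof of Theorem \ref{classthm}}\label{pfclass}

The existence statement is a consequence of standard hyperbolic theory.
We use the notation $\Gamma_x$ of Example~\ref{hypex}, now for any
$m\ge1$ and $n\ge2$.

\begin{prop}\label{hypprop}
Let $P$ be a scalar strictly hyperbolic operator with smooth
coefficients and real principal symbol. Let $\varphi$ be a smooth
defining function of a characteristic hypersurface through $x_0$, with
$\varphi'(x_0)\in\pm\partial\Gamma_{x_0}$. Then $P$ has a $C^\infty$
null solution at $(x_0,\varphi)$.
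\end{prop}

\begin{proof}
Reversing time if necessary, we may assume that
$\varphi'(x_0)\in\partial\Gamma_{x_0}$. The hypersurface is a union of
bicharacteristic curves. So by solving the real eikonal equation we can
change the defining function, keeping its sign, so that
$p(x,\varphi')=0$ near $x_0$. Then $\varphi'(x)\in\partial\Gamma_x$
near $x_0$, since the zeros of $p$ are simple.

In a small neighborhood of $x_0$ the operator $P$ has a forward
fundamental solution $E$, continuous from $C_0^\infty$ to $C^\infty$.
We need two of its properties; see \cite{Le}, \cite[Section 23.2]{H}
and \cite[Section 6.5]{DH}. First, every point of $\supp Eg$ is reached
from $\supp g$ by a curve whose tangents lie in the dual cones of the
$\Gamma_x$. Second, the kernel of $E$ is singular at $(x,y)$ if $x$
follows $y$ on a bicharacteristic curve. The function $\varphi$ is
non-decreasing on the curves of the first kind. Hence $Eg$ is supported
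in $\{\varphi\ge0\}$ if $g$ is.

Take a point slightly before $x_0$ on the bicharacteristic curve given
by $(x_0,\varphi'(x_0))$. Let $K$ be the intersection of
$\{\varphi\ge0\}$ with a small closed ball around that point, not
containing $x_0$. For any neighborhood $U$ of $x_0$ and small $c>0$,
there is a bicharacteristic curve in $\{\varphi=c\}$ which goes from
the interior of $K$ to $U$. By the second property, the functions $g$
with $Eg=0$ in $U$ form a proper closed subspace of the Fr\'echet space
of smooth functions supported in $K$. Let $U$ run through a countable
basis of neighborhoods of $x_0$. By Baire's theorem, some $g$ lies in
none of these subspaces, and then $u=Eg$ is the required null solution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{classthm}]
If $m=1$, then $P$ is locally strictly hyperbolic, $\Gamma_x$ is a half
space, and every real zero of $p(x,\cdot)$ lies in $\partial\Gamma_x$.
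If $m=2$, then $p(x,\cdot)$ is a non-degenerate quadratic form, and it
is indefinite near a characteristic hypersurface. For $n\le3$ it
therefore has Lorentz signature, up to sign, and its real zeros form
the set $\pm\partial\Gamma_x$. In both cases Proposition~\ref{hypprop}
applies to $\varphi$ and to $-\varphi$, which proves (a). Part (b)
follows from Example~\ref{ucpex} when $m\ge3$, and from
Example~\ref{ultraex} when $m=2$ and $n\ge4$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} S. Alinhac, \emph{Non-unicit\'e du probl\`eme de Cauchy},
Ann. of Math. (2) \textbf{117} (1983), 77--108.

\bibitem{AB} S. Alinhac and M. S. Baouendi, \emph{A non uniqueness
result for operators of principal type}, Math. Z. \textbf{220} (1995),
561--568.

\bibitem{Ca} A. P. Calder\'on, \emph{Uniqueness in the Cauchy problem
for partial differential equations}, Amer. J. Math. \textbf{80} (1958),
16--36.

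\bibitem{Co} P. Cohen, \emph{The non-uniqueness of the Cauchy problem},
O.N.R. Technical Report 93, Stanford, 1960.

\bibitem{DH} J. J. Duistermaat and L. H\"ormander, \emph{Fourier
integral operators. II}, Acta Math. \textbf{128} (1972), 183--269.

\bibitem{H63} L. H\"ormander, \emph{Linear partial differential
operators}, Springer, Berlin, 1963.

\bibitem{H75} L. H\"ormander, \emph{Non-uniqueness for the Cauchy
problem}, Lecture Notes in Math. 459, Springer, Berlin, 1975, 36--72.

\bibitem{H} L. H\"ormander, \emph{The analysis of linear partial
differential operators I--IV}, Springer, Berlin, 1983--1985.

\bibitem{JT} H. Jacobowitz and F. Treves, \emph{Nowhere solvable
homogeneous partial differential equations}, Bull. Amer. Math. Soc.
\textbf{8} (1983), 467--469.

\bibitem{Ko} H. Komatsu, \emph{Irregularity of characteristic elements
and construction of null-solutions}, J. Fac. Sci. Univ. Tokyo Sect. IA
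Math. \textbf{23} (1976), 297--342.

\bibitem{Le} J. Leray, \emph{Hyperbolic differential equations},
Institute for Advanced Study, Princeton, 1953.

\bibitem{Mi} S. Mizohata, \emph{Solutions nulles et solutions non
analytiques}, J. Math. Kyoto Univ. \textbf{1} (1962), 271--302.

\bibitem{Ni} L. Nirenberg, \emph{On a question of Hans Lewy}, Russian
Math. Surveys \textbf{29} (1974), 251--262.

\bibitem{Pl} A. Pli\'s, \emph{A smooth linear elliptic differential
equation without any solution in a sphere}, Comm. Pure Appl. Math.
\textbf{14} (1961), 599--617.

\bibitem{RZ} L. Robbiano and C. Zuily, \emph{Uniqueness in the Cauchy
problem for operators with partially holomorphic coefficients}, Invent.
Math. \textbf{131} (1998), 493--539.

\bibitem{Ta} D. Tataru, \emph{Unique continuation for solutions to
PDE's; between H\"ormander's theorem and Holmgren's theorem}, Comm.
Partial Differential Equations \textbf{20} (1995), 855--884.

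\end{thebibliography}

\end{document}
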